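# Tracy–Widom law for the extreme eigenvalues of random inner-product kernel matrices and geometric graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $x_1,\dots,x_N$ be independent uniform points on the unit sphere of $\mathbb R^d$, and let $K$ have zero diagonal and entries $N^{-1/2}f(\sqrt d\langle x_i,x_j\rangle)$. We prove that the extreme eigenvalues of $K$ have Tracy–Widom ($TW_1$) fluctuations when $d\ge cN$ and $f$ is any centred nonlinear function of polynomial growth. No continuity of $f$ is required. The same holds for Gaussian data and odd $f$, which covers thresholded sample covariance matrices. As an application, the second largest and the smallest eigenvalue of a dense spherical random geometric graph are asymptotically Tracy–Widom for all $d\ge cN$.

## 1. Introduction

Let $x_1,\dots,x_N$ be independent random vectors in $\mathbb R^d$ of length close to one. Their inner-product kernel matrix is
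$$K_{ij}=\frac1{\sqrt N}f\big(\sqrt d\,\langle x_i,x_j\rangle\big)\quad(i\ne j),\qquad K_{ii}=0.\tag{1.1}$$
Such matrices arise in kernel methods and in covariance thresholding for sparse principal component analysis [11]. When $f$ is a step function, they are centred adjacency matrices of random geometric graphs [5].

Without the factor $\sqrt d$, a smooth kernel can be linearized [13]. With it, the nonlinearity survives in the limit. For $d\asymp N$, Cheng and Singer [10] found the limiting spectral distribution, which is the free convolution of a shifted and scaled Marchenko–Pastur law with a semicircle law. Other data distributions are treated in [12], and polynomial scalings in [28].

Less is known about extreme eigenvalues. Fan and Montanari [17] proved convergence of $\|K\|$ for odd, continuously differentiable $f$. Kogan, Nandy and Huang [22] obtained first-order results under polynomial scalings. For geometric graphs there are bounds on the second eigenvalue [26] and results on the limiting spectral distribution [6]. When $d\gg N^3$, the graph is close in total variation to an Erdős–Rényi graph [5] and inherits its edge fluctuations [14]. To our knowledge, neither the law nor the order of the edge fluctuations was known for a nonlinear kernel with $d\asymp N$.

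In this paper we show that they are Tracy–Widom throughout the range $d\ge cN$. In general the centring is not the edge of the limiting distribution. When $d\asymp N$, the quadratic component of $f$ moves it by an amount of order $N^{-1/2}$, which exceeds the fluctuations.

The Tracy–Widom law was found for the Gaussian ensembles [31]. It has been proved for Wigner matrices [30, 16], sample covariance matrices [21, 25] and sample correlation matrices [29]. The last two correspond to linear kernels. A recent extension treats sample covariance matrices under concentration of quadratic forms [9]. These results concern matrices with independent entries or sums of independent rank-one matrices, and (1.1) is of neither type.

We use the strategy that Zhang and Pan [32] applied to signal-plus-noise matrices, which goes back to Lee and Schnelli [24, 25]. The matrix is placed in a flow, and its Green function is followed at the moving spectral edge. The time derivative is cancelled by an *optical theorem*, an identity obtained by expanding the Green function in the fluctuations of one row. As in [19], we run the flow for a short time and finish with a theorem of Landon and Yau [23]. The optical theorem then takes the form of the microscopic loop equation of [20].

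This strategy does not need independent entries. It needs concentration of quadratic forms in one row, and nearly Gaussian fourth moments for delocalized linear forms. For regular $f$, results of these two kinds are known [1, 27, 18]. We obtain both for every measurable $f$ of polynomial growth. After Ornstein–Uhlenbeck smoothing, each relevant moment is almost a polynomial of bounded degree in the smoothing parameter. A bound proved under heavy smoothing therefore extrapolates to no smoothing. This step is in the spirit of the polynomial method of [8].

We do not treat $d\ll N$, or data that are neither spherical nor Gaussian. For Gaussian data we take $f$ odd, since otherwise the fluctuating lengths $|x_i|$ can create outliers [17].

Section 2 states the results and Section 3 collects the tools. Section 4 deduces the Tracy–Widom laws from a Green function comparison, which is proved in Section 5. Section 6 proves the local law. Section 7 proves the optical theorem and the estimates for one row.

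## 2. Main Results

### 2.1 Tracy–Widom law for kernel matrices

Fix a constant $C_0$. Both $d$ and $f$ may depend on $N$. Let $\zeta$ be the first coordinate of $\sqrt d\,x_1$.

**Assumption 1.** The vectors $x_i$ are independent, and one of the following holds.

- **(S)** They are uniform on the unit sphere of $\mathbb R^d$.
- **(G)** They have law $\mathcal N(0,I_d/d)$, and $f$ is odd.

**Assumption 2.** $d\ge N/C_0$.

**Assumption 3.** The function $f$ is measurable, $|f(y)|\le C_0(1+|y|)^{C_0}$, and
$$\mathbb Ef(\zeta)=0,\qquad \mathbb Ef(\zeta)^2-(\mathbb E\,\zeta f(\zeta))^2\ge 1/C_0 .$$

The last condition says that $f$ is not linear. Put $q(y)=(y^2-1)/(\operatorname{Var}\zeta^2)^{1/2}$, $a_1=\mathbb E\,\zeta f(\zeta)$ and $a_2=\mathbb E\,q(\zeta)f(\zeta)$. Split $f$ into the orthogonal parts
$$f_1(y)=a_1y,\qquad f_2=a_2q,\qquad f_3=f-f_1-f_2,$$
and set
$$v_l=\mathbb Ef_l(\zeta)^2,\qquad b_1=a_1\sqrt{\frac Nd},\qquad b_2=a_2\sqrt{\frac{2N}{(d-1)(d+2)}},\qquad b_3=0 .$$
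Define
$$\phi(w)=w+\sum_{l=1}^3\frac{v_l}{w-b_l}.\tag{2.1}$$
Let $\omega_+$ be the largest real zero of $\phi'$, and let
$$E_+=\phi(\omega_+),\qquad \gamma^{-3}=\omega_+^4\sum_{l=1}^3\frac{v_l}{(\omega_+-b_l)^3}.\tag{2.2}$$

Eigenvalues are listed in decreasing order. Let $W$ be a GOE matrix, independent of $K$, with $\mathbb EW_{ij}^2=(1+\delta_{ij})/N$. The Airy$_1$ process $\mathfrak a_1>\mathfrak a_2>\cdots$ is the limit of $N^{2/3}(\lambda_j(W)-2)$, and $\mathfrak a_1$ has the law $TW_1$.

**Theorem 2.1.** *Under Assumptions 1–3, for every fixed $k$,*
$$\big(\gamma N^{2/3}(\lambda_j(K)-E_+)\big)_{j\le k}\ \Longrightarrow\ (\mathfrak a_j)_{j\le k}.$$

Replacing $f$ by $-f$ gives the smallest eigenvalues.

**Remark 1.** We give two examples.

*Example 1.* In case (G), hard thresholding $f(y)=y\mathbf 1(|y|>s)$ and soft thresholding $f(y)=\operatorname{sgn}(y)(|y|-s)_+$ are allowed for each fixed $s>0$.

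*Example 2.* In case (S) with $f=q$ and $d=N$, the limiting distribution is the semicircle law on $[-2,2]$. However, $E_+=2+b_2$ with $b_2\sim\sqrt{2/N}$, so $b_2$ cannot be dropped.

### 2.2 Random geometric graphs

Fix $p\in(0,1)$. In case (S), choose $s$ with $\mathbb P(\zeta\ge s)=p$, and join $i\neq j$ if $\sqrt d\langle x_i,x_j\rangle\ge s$. Let $\mathcal A$ be the adjacency matrix. Let $E_+,\gamma$ be the constants (2.2) for $f=\mathbf 1_{[s,\infty)}-p$, and let $\tilde E_+,\tilde\gamma$ be those for $-f$.

**Theorem 2.2.** *Under Assumption 2, for every fixed $k$, each of the vectors*
$$\Big(\gamma N^{2/3}\Big(\frac{\lambda_{j+1}(\mathcal A)+p}{\sqrt N}-E_+\Big)\Big)_{j\le k},\qquad \Big(\tilde\gamma N^{2/3}\Big(-\frac{\lambda_{N+1-j}(\mathcal A)+p}{\sqrt N}-\tilde E_+\Big)\Big)_{j\le k}$$
*converges in distribution to $(\mathfrak a_j)_{j\le k}$.*

**Remark 2.** Put $v=p(1-p)$. For $d\gg N$, expanding (2.2) gives $E_+=2\sqrt v+a_1^3v^{-1}\sqrt{N/d}+O(N/d)$ and $\gamma\to v^{-1/2}$. Also $a_1$ tends to the value $a>0$ of the standard normal density at its $p$-quantile. Hence, if $N^{7/6}d^{-1/2}\to\varkappa\in[0,\infty)$,
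$$N^{2/3}\Big(\frac{\lambda_2(\mathcal A)+p}{\sqrt{Nv}}-2\Big)\Longrightarrow \mathfrak a_1+\varkappa\,a^3v^{-3/2}.$$
For $N\ll d\ll N^{7/3}$ the left side tends to $+\infty$. So the second eigenvalue stops detecting the geometry at $d\asymp N^{7/3}$, whereas the whole graph does so at $d\asymp N^3$ [5].

### 2.3 Local law for kernel matrices

We work along the flow
$$H=H(t)=K+\sqrt t\,W,\qquad 0\le t\le1 .$$
For $H(t)$, replace $v_3$ by $v_3+t$ in (2.1) and (2.2). The dependence on $t$ is usually omitted.

By [4], for $z\in\mathbb C^+$ the equation $\phi(\omega)=z$ has a unique solution $\omega(z)\in\mathbb C^+$. Moreover, $\omega(z)-z$ is the Stieltjes transform of a positive measure of mass $\sum_lv_l$ on $(-\infty,E_+]$. Set
$$m=-1/\omega,\qquad m_+=-1/\omega_+,\qquad G(z)=(H-z)^{-1},\qquad m_N=N^{-1}\operatorname{Tr}G .$$
For a small constant $c_0$, a large constant $L$ and any fixed $\tau>0$, let
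$$\mathcal D=\{z=E+\mathrm i\eta:\ E_+-c_0\le E\le N,\ \ N^{-1+\tau}\le\eta\le L\}.$$
The notation $\prec$ is recalled in Definition 3.1.

**Theorem 2.3 (Strong local law).** *Under Assumptions 1–3, uniformly in $t\in[0,1]$ and $z\in\mathcal D$,*
$$|m_N-m|\prec\frac1{N\eta},\qquad \max_{i,j}|G_{ij}-\delta_{ij}m|\prec\sqrt{\frac{\operatorname{Im}\omega}{N\eta}}+\frac1{N\eta}.$$

**Proposition 2.4 (No outliers).** *For all $\delta,D>0$, we have $\lambda_1(H)\le E_++N^{-2/3+\delta}$ with probability $1-O(N^{-D})$.*

## 3. Preliminaries

**Definition 3.1.** Following [15], we write $X\prec Y$ or $X=O_\prec(Y)$ if $\mathbb P(|X|>N^\delta Y)\le N^{-D}$ for all $\delta,D>0$ and all large $N$. An event holds *with high probability* if its complement has probability $O(N^{-D})$ for every $D$.

The variables whose expectations we take have all moments bounded by powers of $N$. A bound $X\prec Y$ with deterministic $Y\ge N^{-C}$ therefore passes to expectations and $L^p$ norms. Bounds that are uniform in $z$ hold simultaneously in $z$, by Lipschitz continuity and a union bound. All constants are uniform in $t$. We write $\|\cdot\|_{\rm HS}$ for the Hilbert–Schmidt norm, and $\alpha=\alpha(z)=\min(1,|z-E_+|^{1/2})$.

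**Lemma 3.2.** *For small enough $c_0$ the following hold.*

*(i) On $\mathbb C^+$ we have $|\omega|\ge c$ and $|\omega-b_l|\ge c$. The numbers $\omega_+$, $\omega_+-b_l$ and $\gamma$ lie in $[c,C]$.*

*(ii) For $|z-E_+|\le2c_0$, $m$ is a convergent power series in $\sqrt{z-E_+}$, and*
$$m=m_++\gamma^{3/2}\sqrt{z-E_+}+O(|z-E_+|),\qquad \operatorname{Im}m\asymp\operatorname{Im}\omega\asymp\operatorname{Im}\sqrt{z-E_+}.$$

*(iii) For $E\ge E_+-c_0$ we have $|\phi'(\omega)|\asymp\alpha$ and $\eta\le\operatorname{Im}\omega\le C(\alpha+\eta)$. For $E\ge E_+$ we have $\operatorname{Im}\omega\le C\eta/\alpha$.*

*Proof.* The imaginary part of $\phi(\omega)=z$ gives $\sum_lv_l|\omega-b_l|^{-2}<1$, so $|\omega-b_l|\ge\sqrt{v_l}$. Since $v_2+v_3\ge1/C_0$ and $b_2,b_3=O(N^{-1/2})$, this bounds $|\omega|$ and $|\omega-b_2|$ from below. Next, $|\omega-b_1|\ge\max(|a_1|,c-C|a_1|)\ge c'$. The same argument applies to $\omega_+$, which is bounded and lies to the right of every pole of $\phi$. This proves (i).

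In particular $\phi''(\omega_+)\asymp1$. Inverting $\phi$ near $\omega_+$ gives a series in $\sqrt{z-E_+}$ with real coefficients and positive linear coefficient. Its imaginary part is comparable to $\operatorname{Im}\sqrt{z-E_+}>0$, so it equals $\omega(z)$. This gives (ii), and (iii) for $|z-E_+|\le 2c_0$.

The remaining points in (iii) are at distance at least $c_0$ from $(-\infty,E_+]$. There the Stieltjes representation gives $\operatorname{Im}\omega\asymp\eta$ and $|\phi'(\omega)|^{-1}=|\omega'|\le C$, while $|\phi'(\omega)|\le2$ always. ∎

The next lemma replaces the large deviation bounds for independent variables.

**Lemma 3.3 (Large deviation bounds).** *Let $d\ge N/C_0$. Let $\xi$ be standard Gaussian in $\mathbb R^d$ or uniform on the sphere of radius $\sqrt d$. Let $\theta_1,\dots,\theta_n$, $n\le N$, be deterministic unit vectors whose Gram matrix satisfies $\|\rho\|\le C$ and $\max_{j\ne k}|\rho_{jk}|\le N^{-1/4}$. Put $y_j=\langle\xi,\theta_j\rangle$ and*
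$$X_j=F_j(y_j)-\mathbb EF_j(y_j),\qquad \tilde X_j=\tilde F_j(y_j)-\mathbb E\tilde F_j(y_j),$$
*where $F_j,\tilde F_j$ are real, measurable and bounded by $C(1+|y|)^C$. Then, uniformly in deterministic $u$ and $A$:*

*(i) $u^TX\prec\|u\|$.*

*(ii) $X^TA\tilde X-\mathbb EX^TA\tilde X\prec\|A\|_{\rm HS}$.*

*(iii) The fourth cumulant of $N^{-1/2}\sum_jX_j$ is $O_\prec(N^{-1/2})$.*

Write $H=H_1+H_2+H_3$, where $H_l$ is the matrix (1.1) with kernel $f_l$ and $\sqrt tW$ is included in $H_3$. Let $\mathbf h_{l,i}$ and $\mathbf h_i$ be the $i$-th columns of $H_l$ and $H$. By *row $i$* we mean the vector $x_i$ together with the $i$-th row of $W$. Let $\mathbb E_i$ denote integration over row $i$. The operators $\mathbb E_i$ commute.

With high probability, the vectors $\theta_j=x_j/|x_j|$ satisfy the hypotheses of Lemma 3.3 and $|x_j|\in[1/2,2]$. Also $\mathbb E_i(H_l)_{ij}=0$. We apply the lemma with $\xi=\sqrt d\,x_i$ and $F_j=f_l(|x_j|\,\cdot)$. Adding an independent Gaussian vector preserves all three conclusions. So if $u$ and $A$ do not depend on row $i$ and vanish in the index $i$, then
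$$u^T\mathbf h_{l,i}\prec N^{-1/2}\|u\|,\qquad(1-\mathbb E_i)\,\mathbf h_{l,i}^TA\,\mathbf h_{l',i}\prec N^{-1}\|A\|_{\rm HS}.\tag{3.1}$$

**Lemma 3.4 (Covariance of a row).** *Let $\Sigma_l=v_lI+b_lH_l$ and $\Sigma=\sum_l\Sigma_l$. For $j,k\ne i$,*
$$N\,\mathbb E_i\big[(H_l)_{ij}(H_{l'})_{ik}\big]=(\delta_{ll'}\Sigma_l+\Delta_{ll'})_{jk}.$$
*Each $\Delta_{ll'}$ is the same for all $i$ and has the form*
$$\Delta=D_1+\sqrt{N/d}\,(D_2H_1+H_1D_3)+\Delta',\tag{3.2}$$
*where the $D_a$ are diagonal, $\|D_a\|\prec N^{-1/2}$, $\operatorname{Tr}D_a\prec1$ and $\|\Delta'\|_{\rm HS}\prec N^{-1/2}$. Moreover $\|\Delta\|\prec N^{-1/2}$ and $\|\Sigma_l\|\prec1$. With high probability $\|\Sigma_l\|_{\rm HS}\le C\sqrt N$.*

Lemmas 3.3 and 3.4 are proved in Section 7.3, independently of the other results.

For a set $I$ of indices, let $H^{(I)}$ be the minor obtained by deleting them. Let $G^{(I)}$ be its resolvent, padded with zeros. For $a,b\in I$ put
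$$Q^I_{l,ab}=\mathbf h_{l,a}^TG^{(I)}\mathbf h_b-(H_l)_{ab},\qquad Q^I=\sum_lQ_l^I .$$
For $I=\{i\}$ we write $Q_{l,i}$ and $Q_i$. We also set $Z_{l,i}=(1-\mathbb E_i)Q_{l,i}$ and $Z_i=\sum_lZ_{l,i}$. Schur's complement formula and the resolvent identity give the following.

**Lemma 3.5 (Green function identities).**
$$G_{II}=-(z+Q^I)^{-1},\qquad G_{I^cI}=-G^{(I)}H_{I^cI}G_{II},\qquad (H_lG)_{II}=-Q_l^IG_{II},\tag{3.3}$$
$$G-G^{(I)}=G_{\cdot I}(G_{II})^{-1}G_{I\cdot},\qquad \|Gu\|^2=\eta^{-1}\operatorname{Im}u^TGu\quad(u\text{ real}).\tag{3.4}$$

## 4. Green function comparison and Proofs of Theorems 2.1 and 2.2

From now on,
$$\epsilon=1/100,\qquad t_*=N^{-1/3+2\epsilon},\qquad\eta_1=N^{-2/3-\epsilon}.$$

### 4.1 Green function comparison

Let $\chi(x)=\frac12+\frac1\pi\big(2\arctan x-\arctan\frac x2\big)$. This function increases from $0$ to $1$, and $|\chi(x)-\mathbf 1(x>0)|\le C|x|^{-3}$. Given deterministic real numbers $E_1,\dots,E_k=O(N^{-2/3})$, define the smoothed eigenvalue counts
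$$\mathcal X_\nu(t)=\operatorname{Tr}\chi\Big(\frac{H(t)-E_+(t)-E_\nu}{\eta_1}\Big),\qquad \mathcal X=(\mathcal X_1,\dots,\mathcal X_k).$$

**Proposition 4.1.** *If $F:\mathbb R^k\to\mathbb R$ and its derivatives up to order three are bounded, then*
$$\mathbb EF(\mathcal X(t_*))-\mathbb EF(\mathcal X(0))=O(N^{-1/50}).$$

### 4.2 The endpoint of the flow

We use the main theorem of Landon and Yau, stated here for a right edge.

**Theorem 4.2** ([23, Section 2]). *Let $\eta_*=N^{-\beta}$ with $0<\beta\le2/3$. Let $V$ be a deterministic real symmetric $N\times N$ matrix with Stieltjes transform $m_V$. Suppose that $\|V\|\le N^C$, that $\lambda_1(V)\le E_*+\eta_*$, and that*
$$\operatorname{Im}m_V(z)\asymp\operatorname{Im}\sqrt{z-E_*}\qquad\text{for }|E-E_*|\le c,\ \ \eta_*\le\eta\le c.\tag{4.1}$$
*Let $N^\delta\sqrt{\eta_*}\le t\le N^{-\delta}$ for some $\delta>0$. Let $u_V>\lambda_1(V)$ solve $tm_V'(u_V)=1$, and put*
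$$E_V=u_V-tm_V(u_V),\qquad\gamma_V^{-3}=-t^3m_V''(u_V)/2 .$$
*Then a bounded test function with bounded gradient has the same expectation, up to $N^{-c'}$, at $\big(\gamma_VN^{2/3}(\lambda_j(V+\sqrt tW)-E_V)\big)_{j\le k}$ and at $\big(N^{2/3}(\lambda_j(W)-2)\big)_{j\le k}$.*

**Lemma 4.3.** *The vector $\big(\gamma(0)N^{2/3}(\lambda_j(H(t_*))-E_+(t_*))\big)_{j\le k}$ converges in distribution to $(\mathfrak a_j)_{j\le k}$.*

*Proof.* Here $\phi,m,m_N,E_+,\gamma$ refer to $t=0$. We condition on $V=K$ and take $E_*=E_+$ and $\eta_*=N^{-2/3+\epsilon}$.

The bounds on $\|V\|$ and $\lambda_1(V)$ hold with high probability, the latter by Proposition 2.4. If $E-E_+\le2\eta$, then $\operatorname{Im}m\ge c\sqrt\eta\ge cN^{3\epsilon/2}/(N\eta)$, so (4.1) follows from Theorem 2.3. If $\kappa=E-E_+>2\eta$, all eigenvalues are at distance at least $\kappa/2$ from $E$. Hence
$$\eta^{-1}\operatorname{Im}m_N(E+\mathrm i\eta)\asymp\kappa^{-1}\operatorname{Im}m_N(E+\mathrm i\kappa)\asymp\kappa^{-1/2},\tag{4.2}$$
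which is again (4.1).

It remains to identify $E_V$ and $\gamma_V$. By (2.1), the point $u_0=\phi(\omega_+(t_*))$ satisfies $t_*m'(u_0)=1$ and $E_+(t_*)=u_0-t_*m(u_0)$. Lemma 3.2(ii) gives
$$u_0-E_+\sim\gamma^3t_*^2/4,\qquad -t_*^3m''(u_0)/2\sim\gamma^{-3}.$$
Let $r=(u_0-E_+)/2\gg\eta_*$. The function $m_N-m$ is analytic on the disc $|z-u_0|\le r$. It is bounded there, since (4.2) gives $|m_N'|\le Cr^{-1/2}$.

On the boundary circle, $|r^2-(z-u_0)^2|=2r|\operatorname{Im}z|$. Since $\tau$ in Theorem 2.3 is arbitrary, it follows that $(r^2-(z-u_0)^2)(m_N-m)\prec r/N$ on the circle. By the maximum principle, $m_N-m\prec1/(Nr)$ for $|z-u_0|\le r/2$.

Cauchy's estimates now show that, for $|z-u_0|\le r/4$, the first two derivatives of $m_N$ and $m$ agree up to a relative error $O_\prec(N^{-1}r^{-3/2})=O_\prec(N^{-6\epsilon})$. Hence $u_V=u_0+o(r)$ and $\gamma_V=\gamma+o(1)$.

Finally, $E_V$ and $E_+(t_*)$ are the minima of the convex functions $u-t_*m_N(u)$ and $u-t_*m(u)$ on $|u-u_0|\le r/4$. They therefore differ by $O_\prec(t_*/(Nr))=O_\prec(N^{-2/3-2\epsilon})$. Theorem 4.2 gives the claim. ∎

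**Proof of Theorem 2.1.** Let $\ell=N^{-2/3-\epsilon/2}$ and $E=E_+(t)+E_\nu$. By Theorem 2.3,
$$\sum_{j:\,|\lambda_j-E|\ge\ell}\frac{\eta_1^3}{|\lambda_j-E|^3}\le\frac{2N\eta_1^3}{\ell^2}\operatorname{Im}m_N(E+\mathrm i\ell)\prec N^{-3\epsilon/2}.$$
So with high probability, up to $o(1)$, $\mathcal X_\nu$ lies between the numbers of eigenvalues above $E+\ell$ and above $E-\ell$.

Take $F(x)=\prod_\nu F_\nu(x_\nu)$, where $F_\nu$ is smooth and nonincreasing, equals $1$ below $\nu-2/3$, and vanishes above $\nu-1/3$. Then $\mathbb EF(\mathcal X(t))$ lies, up to $o(1)$, between the two probabilities
$$\mathbb P\big(\lambda_\nu(H(t))\le E_+(t)+E_\nu\pm\ell\ \text{ for all }\nu\le k\big).$$
Use this at $t=0$ and $t=t_*$, with $E_\nu=s_\nu\gamma(0)^{-1}N^{-2/3}\pm\ell$ for fixed $s_\nu$. Proposition 4.1, Lemma 4.3 and the continuity of the limiting distribution function prove the theorem. ∎

### 4.3 The adjacency matrix

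Let $\mathbf e=N^{-1/2}\mathbf 1$, where $\mathbf 1$ is the all-ones vector. The next lemma is proved in Section 6.4.

**Lemma 4.4.** *For $t=0$ and $z_0=E_++\mathrm iN^{-1/2}$, we have $\|\mathbf e^TG(z_0)\mathbf e-m_+\|_{L^2}\prec N^{-1/4}$.*

**Proof of Theorem 2.2.** The kernel satisfies Assumption 3 with a constant depending on $p$, since $\zeta$ is asymptotically normal. We have $(\mathcal A+p)/\sqrt N=K+p\sqrt N\,\mathbf e\mathbf e^T$.

Put $\delta=N^{-7/10}$ and $u=\lambda_j(K)-\delta$ with $j\le k$. By Theorem 2.1, with probability tending to one, $|u-E_+|\le N^{-1/2}$ and $u$ is at distance $\delta$ from the spectrum of $K$. Every eigenvalue $\lambda$ then satisfies $|\lambda-z_0|\le3N^{1/5}|\lambda-u|$. The spectral decomposition gives
$$|\mathbf e^T(G(u)-G(z_0))\mathbf e|\le6N^{1/5}\operatorname{Im}\mathbf e^TG(z_0)\mathbf e .$$
By Lemma 4.4, $\mathbf e^TG(u)\mathbf e=m_++o(1)$ in probability. Since $m_+\le-c$, the ratio
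$$\frac{\det(K+p\sqrt N\mathbf e\mathbf e^T-u)}{\det(K-u)}=1+p\sqrt N\,\mathbf e^TG(u)\mathbf e$$
is negative with probability tending to one. By interlacing, the perturbed matrix then has exactly $j+1$ eigenvalues above $u$. Its $(j+1)$-th eigenvalue thus lies in $[\lambda_j(K)-\delta,\lambda_j(K)]$, and $\delta\ll N^{-2/3}$.

For the other edge, apply the same argument to $-K-p\sqrt N\mathbf e\mathbf e^T$. The ratio is now positive, so the $j$-th eigenvalue lies in $[\lambda_j(-K)-\delta,\lambda_j(-K)]$. ∎

## 5. Green function flow and Proof of Proposition 4.1

With $E=E_+(t)+E_\nu$, let $\mathcal Z_\nu=\{E\pm\mathrm i\eta_1,\,E\pm2\mathrm i\eta_1\}$. Give these points the weights $c_{E\pm\mathrm i\eta_1}=\pm1/(\pi\mathrm i)$ and $c_{E\pm2\mathrm i\eta_1}=\mp1/(2\pi\mathrm i)$. With the principal logarithm,
$$\mathcal X_\nu=\sum_{w\in\mathcal Z_\nu}c_w\operatorname{Tr}\log(w-H),\qquad\sum_{w\in\mathcal Z_\nu}c_w=\sum_{w\in\mathcal Z_\nu}c_ww=0.\tag{5.1}$$
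Put $\mathcal C(z,w)=N^{-2}\operatorname{Tr}G(z)G(w)$. For a function $\Phi$ on $\mathbb R^k$, define
$$\mathcal L_z\Phi=\mathcal C(z,z)\Phi(\mathcal X)-2\sum_{\nu}\sum_{w\in\mathcal Z_\nu}c_w\,\mathcal C(z,w)\,\partial_\nu\Phi(\mathcal X).$$

**Lemma 5.1 (Optical theorem).** *Suppose that $\Phi$ and its first two derivatives are bounded. Uniformly in $t\in[0,1]$ and $z\in\bigcup_\nu\mathcal Z_\nu$,*
$$\mathbb E\Big[\big((m_N(z)-m_+)^2-\gamma^3(z-E_+)\big)\Phi(\mathcal X)+\mathcal L_z\Phi\Big]\prec N^{-2/3-1/16+2\epsilon}.$$

**Proof of Proposition 4.1.** Since $\phi'(\omega_+)=0$ and $\partial_t\phi(w)=1/w$, the edge moves with velocity $\dot E_+=-m_+$. By (5.1), this motion contributes $Nm_+\sum_{z\in\mathcal Z_\nu}c_zm_N(z)$ to the derivative of $\mathcal X_\nu$.

The first two derivatives of $\mathcal X_\nu$ with respect to $H$ in a direction $W'$ are $\sum_zc_z\operatorname{Tr}G(z)W'$ and $-\sum_zc_z\operatorname{Tr}(G(z)W')^2$. For an independent GOE matrix $W'$,
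$$\mathbb E_{W'}\operatorname{Tr}(G(z)W')^2=N\big(m_N(z)^2+\mathcal C(z,z)\big),\qquad \mathbb E_{W'}\big[\operatorname{Tr}G(z)W'\,\operatorname{Tr}G(w)W'\big]=2N\mathcal C(z,w).$$
Gaussian integration by parts therefore gives
$$\frac{d}{dt}\mathbb EF(\mathcal X)=-\frac N2\sum_\nu\sum_{z\in\mathcal Z_\nu}c_z\,\mathbb E\Big[\big(m_N(z)^2-2m_+m_N(z)\big)\partial_\nu F(\mathcal X)+\mathcal L_z\partial_\nu F\Big].$$
The two vanishing sums in (5.1) allow us to add $m_+^2-\gamma^3(z-E_+)$ inside the round bracket. Lemma 5.1 then bounds the derivative by $O_\prec(N^{1/3-1/16+2\epsilon})$. Its integral over $[0,t_*]$ is $O_\prec(N^{-1/16+4\epsilon})$, which is $O(N^{-1/50})$. ∎

## 6. Proof of Theorem 2.3 and Proposition 2.4

### 6.1 Weak local law

Define
$$g_l=\frac1N\operatorname{Tr}H_lG,\qquad s_l=\frac1N\operatorname{Tr}\Sigma_lG=v_lm_N+b_lg_l,\qquad\omega_N=z+\sum_ls_l,$$
and $\Lambda=|\omega_N-\omega|+|m_N-m|$. The errors in the self-consistent equations are
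$$R_0=m_N+\frac1{\omega_N},\qquad R_l=g_l+m_Ns_l=\frac1N\sum_iG_{ii}(s_l-Q_{l,i})\quad(l=1,2,3),\tag{6.1}$$
where the last equality uses (3.3). Let $R=\sum_{l=0}^3|R_l|$. The definitions give the exact relations
$$(1+b_lm_N)s_l=v_lm_N+b_lR_l,\qquad(1+b_lm_N)g_l=R_l-v_lm_N^2.\tag{6.2}$$

Suppose that $\Lambda\le c_2$, a small constant. By Lemma 3.2(i), $|\omega_N|$, $|1+b_lm_N|$ and $|1-b_l/\omega_N|$ are bounded below. The first relation in (6.2) gives $s_l=-v_l/(\omega_N-b_l)+O(R)$. Therefore
$$|\phi(\omega_N)-z|\le CR,\qquad\Lambda\le C(|\omega_N-\omega|+R).\tag{6.3}$$

**Lemma 6.1.** *For $I$ of bounded size and $a,b\in I$,*
$$Q^I_{l,ab}-\delta_{ab}s_l\prec\Psi_N:=\sqrt{\frac{\operatorname{Im}m_N}{N\eta}}+\frac1{N\eta}+\frac1{\sqrt N}.$$

*Proof.* By (3.4), $G-G^{(I)}$ has bounded rank, and its norm is at most $2/\eta$. So $\|G^{(I)}\|_{\rm HS}\le CN\Psi_N$ and $\operatorname{Tr}\Sigma_l(G-G^{(I)})\prec1/\eta$. Since $\|\Delta\|_{\rm HS}\prec1$, Lemma 3.4 gives $\mathbb E_aQ^I_{l,aa}=s_l+O_\prec(\Psi_N)$. The case $a=b$ now follows from (3.1).

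For $a\ne b$, use the first bound of (3.1) in row $a$ and then in row $b$:
$$\mathbf h_{l,a}^TG^{(I)}\mathbf h_b\prec N^{-1/2}\|G^{(I)}\mathbf h_b\|\prec N^{-1}\|G^{(I)}\|_{\rm HS}.$$
In both cases $(H_l)_{ab}\prec N^{-1/2}$. ∎

**Lemma 6.2 (Stability).** *There is $c_1>0$, independent of $L\ge1$, with the following property. Fix $E\ge E_+-c_0$. Let $w(\eta)$ be continuous and $\delta(\eta)$ nonincreasing on $[\eta',L]$. Suppose that on this interval $\beta:=|w-\omega(z)|\le c_1$ and $|\phi(w)-z|\le\delta$. Then $\beta\le C\delta/(\alpha+\sqrt\delta)$.*

*Proof.* Taylor's formula and Lemma 3.2 give $\delta\ge c\alpha\beta-C\beta^2$. Hence, for small $c_1$,
$$\beta\le c_1\alpha\quad\Longrightarrow\quad\beta\le C_1\delta/\alpha.\tag{6.4}$$
Near $E_+$ we have $|\phi''(\omega)|\ge c$, so also $\delta\ge c\beta^2-C\alpha\beta$. Thus $\beta\le C(\alpha+\sqrt\delta)$. Away from $E_+$ this last bound is trivial.

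The set of $\eta$ with $2C_1\delta\le c_1\alpha^2$ is empty or an interval ending at $L$, where $\alpha=1$. On it, (6.4) excludes $\beta\in(c_1\alpha/2,c_1\alpha]$. By continuity, $\beta\le C_1\delta/\alpha$ on the whole interval. Outside it, $\alpha\le C\sqrt\delta$, so $\beta\le C\sqrt\delta$. ∎

Take $c_2\le c_1$. On $\{\Lambda\le c_2\}$ we have $\Psi_N\le C(N\eta)^{-1/2}$. Lemma 6.1 and (3.3) then give $G_{ii}=-1/\omega_N+O_\prec(\Psi_N)$, and (6.1) gives $R\prec(N\eta)^{-1/2}$.

At $\eta=L$ we have $|s_l|\le N^{-1}\|\Sigma_l\|_{\rm HS}\|G\|_{\rm HS}\le C/L$. So $\Lambda<c_2$ there if $L$ is large. Now decrease $\eta$ with $E$ fixed. As long as $\Lambda\le c_2$, (6.3) and Lemma 6.2 give $\Lambda\prec(N\eta)^{-1/4}$. By continuity, with high probability $\Lambda$ never reaches $c_2$. We obtain the weak law
$$\Lambda\prec(N\eta)^{-1/4}\qquad\text{on }\mathcal D.\tag{6.5}$$

### 6.2 Fluctuation Lemma and Strong Local Law

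**Lemma 6.3.** *Suppose that $\Lambda\prec(N\eta)^{-\sigma}$ on $\mathcal D$ for some $\sigma\in[1/4,1]$. Put*
$$\Psi^2=\frac{\operatorname{Im}\omega+(N\eta)^{-\sigma}}{N\eta}.$$
*Then $R\prec\Psi^2$, and*
$$s_l-Q_{l,i}=\frac{(G\Sigma_lG)_{ii}}{NG_{ii}}-Z_{l,i}+O_\prec(N^{-1/2}\Psi),\qquad\frac{(G\Sigma_lG)_{ii}}{NG_{ii}}\prec\Psi^2,\qquad Z_{l,i}\prec\Psi.\tag{6.6}$$

*Proof.* We have $\Psi_N\prec\Psi$ and $\max(N^{-1/2},(N\eta)^{-1})\le\Psi\le N^{-c}$.

*Step 1: proof of (6.6).* The bound on $Z_{l,i}$ follows from (3.1). By (3.4) and Lemma 6.1,
$$\frac{\|Ge_i\|^2}{N|G_{ii}|}=\frac{|G_{ii}|\operatorname{Im}(z+Q_i)}{N\eta}\prec\Psi^2,$$
which gives the middle bound.

By Lemma 3.4 and (3.4), the error in the first formula is a sum of terms $N^{-1}\operatorname{Tr}\Delta G^{(i)}$. Replacing $G^{(i)}$ by $G$ costs $O_\prec(\|\Delta\|\Psi^2)$. By (3.3) and Lemma 6.1,
$$G_{jj}=-1/\omega_N+O_\prec(\Psi),\qquad(H_1G)_{jj}=s_1/\omega_N+O_\prec(\Psi).$$
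The leading terms are bounded and do not depend on $j$. So (3.2) gives $N^{-1}\operatorname{Tr}\Delta G\prec N^{-1}+N^{-1/2}\Psi$, as required.

*Step 2: fluctuation averaging.* We show that $N^{-1}\sum_iZ_{l,i}\prec\Psi^2$, adapting the argument of [15]. Let $A$ be a nonempty set of bounded size with $i\notin A$, and put $I=A\cup\{i\}$. For $B\subset A$, let $Q_{l,i}^{(B)}$ be $Q_{l,i}$ computed for the minor $H^{(B)}$. With $J=A\setminus B$, applying (3.3) to that minor gives
$$Q_{l,i}^{(B)}=Q^I_{l,ii}-Q^I_{l,iJ}\,(z+Q^I_{JJ})^{-1}Q^I_{Ji}.$$

By Lemma 6.1, the diagonal entries of $z+Q^I$ are bounded below in modulus, and all off-diagonal entries are $O_\prec(\Psi)$. Expanding the inverse around its diagonal writes the second term as a convergent sum over closed paths from $i$ through $J$. In $\sum_{B\subset A}(-1)^{|B|}Q^{(B)}_{l,i}$, only paths visiting every point of $A$ survive. This sum is therefore $O_\prec(\Psi^{|A|+1})$. Since $1-\mathbb E_j$ annihilates $Q^{(B)}_{l,i}$ for $j\in B$, we get, for every fixed $p$,
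$$\Big\|\prod_{j\in A}(1-\mathbb E_j)Z_{l,i}\Big\|_{L^p}\prec\Psi^{|A|+1}.\tag{6.7}$$
This also holds for empty $A$.

For even $p$, expand $\mathbb E|N^{-1}\sum_iZ_{l,i}|^p$ as a sum over $(i_1,\dots,i_p)$. Suppose that exactly $r$ indices occur only once. For each such index $j$, insert $1=\mathbb E_j+(1-\mathbb E_j)$ in every factor whose own index is not $j$. The expectation vanishes unless at least one of these factors receives $1-\mathbb E_j$. By (6.7), the tuple contributes $O_\prec(\Psi^{p+r})$.

There are $O(N^{(p+r)/2})$ such tuples. The moment is thus $O_\prec\big(\sum_r\Psi^{p+r}N^{-(p-r)/2}\big)=O_\prec(\Psi^{2p})$, which proves the claim.

*Step 3.* By (6.6),
$$s_l-Q_{l,i}=-Z_{l,i}+O_\prec(\Psi^2),\qquad G_{ii}=-\omega_N^{-1}+\omega_N^{-2}Z_i+O_\prec(\Psi^2).$$
Inserting these in (6.1) and using Step 2 gives $R\prec\Psi^2$. ∎

**Proof of Theorem 2.3.** Assume that $\Lambda\prec(N\eta)^{-\sigma}$ on $\mathcal D$. Lemma 6.3 and (6.3) give
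$$|\phi(\omega_N)-z|\prec\frac{\alpha+(N\eta)^{-\sigma}}{N\eta}.$$
The right side is nonincreasing in $\eta$, so Lemma 6.2 yields $\Lambda\prec(N\eta)^{-(1+\sigma)/2}$. Iterating from (6.5) gives $\Lambda\prec(N\eta)^{-1}$. The entrywise bound follows from (3.3) and Lemma 6.1 with $I=\{i,j\}$. ∎

From now on Lemma 6.3 is used with $\sigma=1$.

### 6.3 Proof of Proposition 2.4

We may take $\delta$ small. Since $\|H\|\le\|H\|_{\rm HS}\prec\sqrt N$, it suffices to exclude eigenvalues $E\le N$ with $\kappa=E-E_+\ge N^{-2/3+\delta}$.

Put $\alpha_0=\min(1,\sqrt\kappa)$ and $\eta=N^{-\delta/8}\sqrt{\alpha_0/N}$. Then $\alpha\asymp\alpha_0$, and
$$N\eta\alpha\ge cN^{5\delta/8},\qquad\operatorname{Im}\omega\le\frac{C\eta}\alpha\le\frac{CN^{-\delta/4}}{N\eta}.$$
The first inequality and $\Lambda\prec(N\eta)^{-1}$ show that (6.4) applies. The second shows that $R\prec(N\eta)^{-2}$. Hence $\Lambda\prec(N\eta)^{-2}\alpha^{-1}$.

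So with high probability $\operatorname{Im}m_N(E+\mathrm i\eta)<1/(N\eta)$ for all these $E$. An eigenvalue at $E$ would contradict this. ∎

### 6.4 Proof of Lemma 4.4

At $z_0$ we have $\Psi\asymp N^{-3/8}$ and $m_N-m_+\prec N^{-1/4}$. Put $Y_i=\mathbf h_i^TG^{(i)}\mathbf 1$, so that $\mathbb E_iY_i=0$. By (3.3), $(G\mathbf 1)_i=G_{ii}(1-Y_i)$. Hence
$$\Gamma:=\mathbf e^TG\mathbf e-m_N=-\frac mN\sum_iY_i+O_\prec\Big(\frac\Psi N\sum_i|Y_i|\Big).$$

Let $Y_a'=\mathbf h_a^TG^{(\{1,2\})}\mathbf 1$ for $a=1,2$. Again by (3.3),
$$Y_1-Y_1'=-\frac{G_{12}}{G_{11}}(1-Y_2'),$$
and likewise with $1$ and $2$ exchanged. These two identities imply $Y_a-Y_a'\prec\Psi(1+|Y_1|+|Y_2|)$.

Since $Y_1'$ does not depend on row $2$, and $Y_2'$ does not depend on row $1$, we have $\mathbb EY_1\overline{Y_2}=\mathbb E(Y_1-Y_1')\overline{(Y_2-Y_2')}$. Exchangeability and $\Psi^2\ge1/N$ now give
$$\mathbb E|\Gamma|^2\prec\Psi^2(1+\mathbb E|Y_1|^2).$$

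Next, $G^{(1)}\mathbf 1=G\mathbf 1-(1-Y_1)Ge_1$ and $\|Ge_1\|\prec\sqrt N\Psi$. So (3.1) gives $Y_1\prec\|G\mathbf e\|+\Psi(1+|Y_1|)$, and hence $Y_1\prec1+\|G\mathbf e\|$. By (3.4), $\|G\mathbf e\|^2\prec N^{1/2}(N^{-1/4}+|\Gamma|)$. Altogether,
$$\|\Gamma\|_{L^2}^2\prec N^{-1/4}\big(N^{-1/4}+\|\Gamma\|_{L^2}\big),$$
which implies $\|\Gamma\|_{L^2}\prec N^{-1/4}$. ∎

## 7. Optical Theorem

In Sections 7.1 and 7.2 we put $\Psi=N^{-1/3+\epsilon}$. We write $X\simeq Y$ if $X-Y\prec N^{-1/16}\Psi^2$. Errors $O_\prec(\Psi^3)$ and $O_\prec(N^{-1/2}\Psi)$ are negligible in this sense.

Spectral parameters lie in the window $|z-E_+|\le N^{-2/3+\epsilon}$, $|\operatorname{Im}z|\ge\eta_1/2$. By Section 6 and complex conjugation, (6.6) holds in this window, and
$$|m_N-m_+|+|z+Q_i-\omega_+|\prec\Psi,\qquad R\prec\Psi^2,\qquad\|Ge_i\|\prec\sqrt N\Psi,\qquad\|G^{(i)}\|_{\rm HS}\prec N\Psi.\tag{7.1}$$
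Set $\varsigma_l=v_l/(1+b_lm_+)^2$.

### 7.1 Second-order terms

**Lemma 7.1.** *For $z,w\in\bigcup_\nu\mathcal Z_\nu$, we have $N^{-2}\operatorname{Tr}G(w)\Sigma_lG(z)\simeq\varsigma_l\,\mathcal C(z,w)$.*

*Proof.* By the resolvent identity, the difference of the two sides is $N^{-1}$ times the divided difference of $s_l-\varsigma_lm_N$ at $z$ and $w$. By (6.2) and (7.1), this analytic function equals one real constant plus $O_\prec(\Psi^2)$ on both halves of the window.

Its divided difference is therefore $O_\prec(\Psi^2/\eta_1)$. This is immediate if $|z-w|\ge\eta_1/4$, and follows from Cauchy's estimate otherwise. Finally, $(N\eta_1)^{-1}=\Psi$. ∎

**Lemma 7.2.** *Let $A=G^{(i)}(z)$ and $B=G^{(i)}(w)$. Then*
$$\mathbb E_i[Z_{l,i}(z)Z_i(w)]\simeq2N^{-2}\operatorname{Tr}\Sigma_lA\Sigma B.$$

*Proof.* The entry $H_{ii}$ contributes $O(1/N)$. Without it, the left side is the conditional covariance of $\mathbf h_{l,i}^TA\mathbf h_i$ and $\mathbf h_i^TB\mathbf h_i$. Both sides are then bilinear in $(A,B)$. By (3.1) and Lemma 3.4, both are $O_\prec(N^{-2}\|A\|_{\rm HS}\|B\|_{\rm HS})$.

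Let $(\mu_a,u_a)$ be the eigenpairs of $H^{(i)}$. Put $\ell=N^{-5/12}$ and $\mathcal N=\{a:|\mu_a-E_+|\le\ell\}$. The local law and (3.4) give $\operatorname{Im}\operatorname{Tr}G^{(i)}(E_++\mathrm i\ell)\prec N\sqrt\ell$. Hence
$$|\mathcal N|\prec N\ell^{3/2}=N^{3/8},\qquad\sum_{a\notin\mathcal N}\frac1{|\mu_a-z|^2}\prec N\ell^{-1/2}\le N^{-1/8}(N\Psi)^2 .$$
So, up to a negligible error, we may replace $A$ and $B$ on both sides by their spectral parts on $\mathcal N$.

By Lemma 6.1, $G^{(i)}_{jj}=-1/(z+Q^{\{i,j\}}_{jj})$ is bounded on all of $\mathcal D$ with high probability. Evaluating it at $\mu_a+\mathrm iN^{-1+\tau}$ shows that $\|u_a\|_\infty\prec N^{-1/2}$ for $a\in\mathcal N$. Lemma 3.3(iii) and polarization then bound the conditional joint cumulant:
$$\operatorname{cum}\big(u_a^T\mathbf h_{l,i},\,u_a^T\mathbf h_i,\,u_b^T\mathbf h_i,\,u_b^T\mathbf h_i\big)\prec N^{-5/2},\qquad a,b\in\mathcal N.$$

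For centred variables, $\operatorname{Cov}(X_1X_2,X_3X_4)$ is the joint cumulant plus the two cross pairings. By Lemma 3.4 the pairings give the claimed trace, and the matrices $\Delta$ contribute $O_\prec(N^{-1/2}\Psi^2)$. By the Cauchy–Schwarz inequality, the cumulants contribute
$$O_\prec\big(N^{-5/2}|\mathcal N|\,\|A\|_{\rm HS}\|B\|_{\rm HS}\big)=O_\prec(N^{-1/8}\Psi^2).\qquad∎$$

**Lemma 7.3.** *Let $Y$ and $Y^{[i]}$ be bounded random variables. Suppose that $Y^{[i]}$ does not depend on row $i$ and that $Y^{[i]}-Y\prec\Psi$. Then, for $z,w\in\bigcup_\nu\mathcal Z_\nu$,*
$$\frac1N\sum_i\mathbb E\big[Z_{l,i}(z)Z_i(w)Y^{[i]}\big]\simeq2\omega_+^2\varsigma_l\,\mathbb E[\mathcal C(z,w)Y].$$

*Proof.* Take $A,B$ as in Lemma 7.2. The matrix $B\Sigma_lA$ does not depend on row $i$. So Lemma 3.4 gives
$$N^{-2}\operatorname{Tr}\Sigma_lA\Sigma B\simeq N^{-1}\mathbb E_i\,\mathbf h_i^TB\Sigma_lA\mathbf h_i .$$
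By (3.3), $A\mathbf h_i=e_i-G(z)e_i/G_{ii}(z)$, and similarly for $B$. With (7.1), this yields
$$N^{-1}\mathbf h_i^TB\Sigma_lA\mathbf h_i\simeq\omega_+^2N^{-1}\big(G(w)\Sigma_lG(z)\big)_{ii},$$
and the right side is $O_\prec(\Psi^2)$.

Multiply Lemma 7.2 by $Y^{[i]}$, take expectations and use these two relations. Replacing $Y^{[i]}$ by $Y$ then costs $O_\prec(\Psi^3)$. Averaging over $i$ and applying Lemma 7.1 proves the claim. ∎

### 7.2 Proof of Lemma 5.1

By (6.1), (6.6) and Lemma 7.1,
$$\mathbb E[R_l\Phi(\mathcal X)]\simeq\varsigma_l\,\mathbb E[\mathcal C(z,z)\Phi(\mathcal X)]-\frac1N\sum_i\mathbb E[Z_{l,i}G_{ii}\Phi(\mathcal X)].\tag{7.2}$$
We expand the last term in the fluctuations of row $i$.

We have $\det(w-H)=(w+Q_i(w))\det(w-H^{(i)})$. By interlacing, the imaginary part of $\operatorname{Tr}\log(w-H)-\operatorname{Tr}\log(w-H^{(i)})$ lies in $(-\pi,\pi)$. Hence (5.1) gives
$$\mathcal X_\nu=\sum_{w\in\mathcal Z_\nu}c_w\Big(\operatorname{Tr}\log(w-H^{(i)})+\log(w+Q_i(w))\Big).$$
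Let $\mathcal X^{[i]}_\nu$ be the same expression with $\mathbb E_iQ_i$ in place of $Q_i$. It does not depend on row $i$. By (7.1),
$$\mathcal X_\nu=\mathcal X_\nu^{[i]}+\frac1{\omega_+}\sum_{w\in\mathcal Z_\nu}c_wZ_i(w)+O_\prec(\Psi^2),\qquad G_{ii}=-\frac1{z+\mathbb E_iQ_i}+\frac{Z_i(z)}{\omega_+^2}+O_\prec(\Psi^2).$$
Taylor's formula gives
$$G_{ii}\Phi(\mathcal X)=-\frac{\Phi(\mathcal X^{[i]})}{z+\mathbb E_iQ_i}+\frac1{\omega_+^2}\Big(Z_i(z)\Phi(\mathcal X^{[i]})-\sum_\nu\sum_{w\in\mathcal Z_\nu}c_wZ_i(w)\,\partial_\nu\Phi(\mathcal X^{[i]})\Big)+O_\prec(\Psi^2).$$

Insert this in (7.2). The first term drops out because $\mathbb E_iZ_{l,i}=0$. Lemma 7.3 evaluates the others, and we obtain
$$\mathbb E[R_l\Phi(\mathcal X)]\simeq-\varsigma_l\,\mathbb E[\mathcal L_z\Phi],\qquad l=1,2,3.\tag{7.3}$$

It remains to combine these three identities. Since $\sum_lg_l=1+zm_N$, the second relation in (6.2) gives
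$$1+zm_N+\sum_l\frac{v_lm_N^2}{1+b_lm_N}=\sum_l\frac{R_l}{1+b_lm_N}.\tag{7.4}$$
The left side equals $m_N(z-\phi(-1/m_N))$. At $z=E_+$, this function of $m_N$ has a double zero at $m_+$. Half of its second derivative there is
$$\varpi=\sum_l\frac{v_l}{(1+b_lm_+)^3}=\sum_l\frac{\varsigma_l}{1+b_lm_+}=-\frac{m_+}{\gamma^3}\asymp1,$$
where the last equality is (2.2). Expanding (7.4) with the help of (7.1) gives
$$\varpi\big((m_N-m_+)^2-\gamma^3(z-E_+)\big)=\sum_l\frac{R_l}{1+b_lm_+}+O_\prec(\Psi^3).$$
Multiply by $\Phi(\mathcal X)$, take expectations and use (7.3). The right side becomes $-\varpi\,\mathbb E[\mathcal L_z\Phi]$, up to a negligible error. Dividing by $\varpi$ proves the lemma. ∎

### 7.3 Proof of Lemma 3.3 and Lemma 3.4

**Proof of Lemma 3.3.** We may assume that $u$ and $A$ are real, with $\|u\|=\|A\|_{\rm HS}=1$.

*Step 1: finitely many coordinates.* Let $J$ be a set of $s$ indices, with $s$ fixed. The density of $y_J$ with respect to the standard Gaussian measure $\mathsf g$ on $\mathbb R^s$ is $r=c\,e^\Theta$, with $c=O(1)$. In the Gaussian and spherical cases respectively,
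$$\Theta(y)=\frac{|y|^2-y^T\rho_{JJ}^{-1}y}2,\qquad\Theta(y)=\frac{|y|^2}2+\frac{d-s-2}2\log\Big(1-\frac{y^T\rho_{JJ}^{-1}y}d\Big)_+ .$$
Since $\rho_{JJ}=I+O(N^{-1/4})$, we have $r\le Ce^{|y|^2/8}$ everywhere, and $|\Theta|\le N^{-1/5}$ on the ball $|y|\le\log N$.

Fix $D$, and truncate the Taylor series of the logarithm and the exponential. This gives a polynomial $P$ with $|r-P|\le N^{-D}$ on the ball. Its degree and coefficients are bounded in terms of $s$ and $D$. Outside the ball, both $r$ and $P$ have $L^2(\mathsf g)$ norm $O(e^{-c\log^2N})$. Thus
$$\|r-P\|_{L^2(\mathsf g)}\le2N^{-D}.\tag{7.5}$$

*Step 2: extrapolation.* For $\vartheta\in[0,1]$, let $y_j^\vartheta=\vartheta y_j+\sqrt{1-\vartheta^2}\,w_j$, with independent standard Gaussians $w_j$. Define $X$ and $\tilde X$ from $y^\vartheta$, centred under its law. The lemma is the case $\vartheta=1$.

The vector $y_J^\vartheta$ has density $T_\vartheta r$, where $T_\vartheta$ is the Ornstein–Uhlenbeck operator. This operator is a contraction on $L^2(\mathsf g)$, and it multiplies Hermite polynomials of degree $j$ by $\vartheta^j$. Let $F$ be bounded in $L^2(\mathsf g)$. By (7.5), $\mathbb EF(y_J^\vartheta)$ is bounded, and on $[0,1]$ it is within $O(N^{-D})$ of a polynomial in $\vartheta$ of bounded degree.

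Fix an even $p$. Let $M(\vartheta)$ be the $p$-th moment of the variable in (i) or (ii), or the cumulant in (iii). Then $M$ is a sum of at most $N^{C_p}$ terms. Each term is a bounded coefficient times a product of boundedly many expectations of the kind just considered.

Taking $D$ large, we find that $M$ is within $N^{-1}$, on $[0,1]$, of a polynomial whose degree does not depend on $N$. All norms on polynomials of a given degree are equivalent, so
$$|M(1)|\le C_p\Big(\sup_{0\le\vartheta\le1/2}|M(\vartheta)|+N^{-1}\Big).$$
By Markov's inequality, it suffices to prove (i)–(iii) uniformly for $\vartheta\le1/2$.

*Step 3: (i) and (ii) for $\vartheta\le1/2$.* Write $X=U+V$ with $U=\mathbb E[X\mid\xi]$, and similarly $\tilde X=\tilde U+\tilde V$. Given $\xi$, the pairs $(V_j,\tilde V_j)$ are independent and centred.

The variable $U_j$ and the conditional moments of $(V_j,\tilde V_j)$ are functions of $y_j$ built from Gaussian convolutions of variance at least $3/4$. They are therefore smooth, and they and their derivatives grow at most polynomially. Note also that $\max_j|y_j|\prec1$.

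The law of $\xi$ satisfies a logarithmic Sobolev inequality with a bounded constant. By [2] and $\|\rho\|\le C$, every smooth function $\Xi$ of $y=(y_1,\dots,y_n)$ satisfies
$$\|\Xi-\mathbb E\Xi\|_{L^p}\le C_p\big\|\,|\nabla_y\Xi|\,\big\|_{L^p}.\tag{7.6}$$
This gives $u^TU\prec1$. Burkholder's inequality, conditionally on $\xi$, gives $u^TV\prec1$. This proves (i). Applying the first bound to the rows and columns of $A$ also gives $\|A\tilde U\|+\|A^TU\|\prec1$.

It follows that the gradient of $U^TA\tilde U$ is $O_\prec(1)$. So is the gradient of $\mathbb E[V^TA\tilde V\mid\xi]=\sum_jA_{jj}\mathbb E[V_j\tilde V_j\mid\xi]$. By (7.6), both fluctuate by $O_\prec(1)$. The remaining terms are
$$U^TA\tilde V,\qquad V^TA\tilde U,\qquad V^TA\tilde V-\mathbb E[V^TA\tilde V\mid\xi].$$
Given $\xi$, these are centred linear and quadratic forms in independent pairs. They are $O_\prec(1)$ by Burkholder's inequality. This proves (ii).

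*Step 4: (iii) for $\vartheta\le1/2$.* Let $S=N^{-1/2}\sum_jU_j$, $S'=N^{-1/2}\sum_jV_j$ and $\Upsilon=\mathbb E[S'^2\mid\xi]$. By (7.6) and conditional independence,
$$\Upsilon-\mathbb E\Upsilon\prec N^{-1/2},\qquad\mathbb E[S'^3\mid\xi]\prec N^{-1/2},\qquad\mathbb E[S'^4\mid\xi]-3\Upsilon^2\prec N^{-1}.$$
Expanding $\mathbb E(S+S')^4$ shows that the fourth cumulants of $S+S'$ and $S$ differ by $O_\prec(N^{-1/2})$.

For $S$ we use the second-order Poincaré argument of [7]. As a function of $\xi$, $S$ has gradient $O_\prec(1)$ and Hessian of operator norm $O_\prec(N^{-1/2})$. In the Gaussian case put $g=\xi$. In the spherical case write $\xi=\sqrt d\,g/|g|$ with $g$ standard Gaussian. The same two bounds hold in the variable $g$. Indeed, the chain rule adds only $O_\prec(d^{-1/2})$ to the Hessian, and $\sqrt d/|g|$ has bounded moments.

Let $g_s=sg+\sqrt{1-s^2}\,g'$, with $g'$ an independent copy of $g$, and put $\Gamma_s=\langle\nabla S(g),\nabla S(g_s)\rangle$. The Gaussian covariance formula gives
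$$\mathbb ES^2=\int_0^1\mathbb E\Gamma_s\,ds,\qquad\mathbb ES^4=3\int_0^1\mathbb E[S^2\Gamma_s]\,ds.$$
The fourth cumulant of $S$ is thus $3\int_0^1\operatorname{Cov}(S^2,\Gamma_s)\,ds$. The gradient of $\Gamma_s$ in $(g,g')$ is $O_\prec(N^{-1/2})$. The Poincaré inequality gives $\operatorname{Var}\Gamma_s\prec N^{-1}$, and (iii) follows. ∎

**Proof of Lemma 3.4.** The matrix $W$ contributes $t\delta_{jk}$ when $l=l'=3$, and this is included in $v_3$. Put $\rho_{jk}=\langle x_j,x_k\rangle$. Then $\rho_{jk}\prec d^{-1/2}$ for $j\ne k$, and $\|\rho\|\le C$ with high probability. In particular $\sqrt{N/d}\,\|H_1\|\le C$. Also $\|b_2H_2\|_{\rm HS}\prec1$. These facts give all the norm bounds once (3.2) is proved.

*Case (S).* Let $q_n$ be the orthonormal polynomials of $\zeta$, and let $P_n(x)=q_n(\sqrt d\,x)/q_n(\sqrt d)$. If $f_l=\sum_n\hat f_l(n)q_n$, the Funk–Hecke formula [3] states that
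$$\mathbb E_i\big[f_l(\sqrt d\rho_{ij})f_{l'}(\sqrt d\rho_{ik})\big]=\sum_n\hat f_l(n)\hat f_{l'}(n)P_n(\rho_{jk}).$$
This vanishes for $l\ne l'$. Since $q_1(\sqrt d)^2=d$ and $q_2(\sqrt d)^2=(d-1)(d+2)/2$, it equals $(\Sigma_l)_{jk}$ for $l=l'\le2$.

For $l=l'=3$, only degrees $n\ge3$ occur. Laplace's formula [3] reads $P_n(x)=\mathbb E(x+\mathrm i\sqrt{1-x^2}\,u)^n$, where $u$ is a coordinate of a uniform unit vector in $\mathbb R^{d-1}$. The base has modulus at most one, so $|P_n(x)|\le C(|x|^3+d^{-3/2})$ for all $n\ge3$. Thus $\Delta_{33}$ has zero diagonal and entries $O_\prec(N^{-3/2})$. It is of the type $\Delta'$.

*Case (G).* Here $f_2=0$. Put $r_j=|x_j|$ and $\beta_l(r)=r^{-1}\mathbb E\,\zeta f_l(r\zeta)$, so that $\beta_1\equiv a_1$ and $\beta_3(1)=0$. Since the $f_l$ are odd, Mehler's formula gives, for $j\ne k$,
$$\mathbb E_i\big[f_l(\sqrt d\rho_{ij})f_{l'}(\sqrt d\rho_{ik})\big]=\beta_l(r_j)\beta_{l'}(r_k)\rho_{jk}+O_\prec(N^{-3/2}).$$
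For $j=k$, the expectation is $\mathbb E_\zeta[f_l(r_j\zeta)f_{l'}(r_j\zeta)]$. These functions of $r$ have bounded derivatives on $[1/2,2]$, as one sees by moving $r$ into the Gaussian density.

If such a function $\psi$ vanishes at $1$, then $\psi(r_j)=\frac12\psi'(1)(r_j^2-1)+O_\prec(1/d)$. Hence $\operatorname{diag}(\psi(r_j))$ has norm $O_\prec(N^{-1/2})$ and trace $O_\prec(1)$. The diagonal corrections are therefore of the type $D_1$.

Off the diagonal, $a_1\rho_{jk}=\sqrt{N/d}\,(H_1)_{jk}$. The pair $(l,l')=(1,1)$ gives $b_1H_1$. The pairs $(3,1)$ and $(1,3)$ give the terms with $D_2$ and $D_3$. The pair $(3,3)$ and the remainders have entries $O_\prec(N^{-3/2})$, and form $\Delta'$. ∎

## References

[1] R. Adamczak. A note on the Hanson–Wright inequality for random vectors with dependencies. *Electron. Commun. Probab.* 20 (2015).

[2] S. Aida and D. Stroock. Moment estimates derived from Poincaré and logarithmic Sobolev inequalities. *Math. Res. Lett.* 1 (1994).

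[3] K. Atkinson and W. Han. *Spherical Harmonics and Approximations on the Unit Sphere: An Introduction.* Springer, 2012.

[4] P. Biane. On the free convolution with a semi-circular distribution. *Indiana Univ. Math. J.* 46 (1997).

[5] S. Bubeck, J. Ding, R. Eldan and M. Rácz. Testing for high-dimensional geometry in random graphs. *Random Structures Algorithms* 49 (2016).

[6] Y. Cao and Y. Zhu. Spectra of high-dimensional sparse random geometric graphs. Preprint, 2025.

[7] S. Chatterjee. Fluctuations of eigenvalues and second order Poincaré inequalities. *Probab. Theory Related Fields* 143 (2009).

[8] C.-F. Chen, J. Garza-Vargas, J. Tropp and R. van Handel. A new approach to strong convergence. arXiv:2405.16026.

[9] G. Chen and X. Lyu. Tracy–Widom law for sample covariance matrices under quadratic form concentration. arXiv:2610.41416.

[10] X. Cheng and A. Singer. The spectrum of random inner-product kernel matrices. *Random Matrices Theory Appl.* 2 (2013).

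[11] Y. Deshpande and A. Montanari. Sparse PCA via covariance thresholding. *J. Mach. Learn. Res.* 17 (2016).

[12] Y. Do and V. Vu. The spectrum of random kernel matrices: universality results for rough and varying kernels. *Random Matrices Theory Appl.* 2 (2013).

[13] N. El Karoui. The spectrum of kernel random matrices. *Ann. Statist.* 38 (2010).

[14] L. Erdős, A. Knowles, H.-T. Yau and J. Yin. Spectral statistics of Erdős–Rényi graphs II. *Comm. Math. Phys.* 314 (2012).

[15] L. Erdős, A. Knowles, H.-T. Yau and J. Yin. The local semicircle law for a general class of random matrices. *Electron. J. Probab.* 18 (2013).

[16] L. Erdős, H.-T. Yau and J. Yin. Rigidity of eigenvalues of generalized Wigner matrices. *Adv. Math.* 229 (2012).

[17] Z. Fan and A. Montanari. The spectral norm of random inner-product kernel matrices. *Probab. Theory Related Fields* 173 (2019).

[18] H. Hu and Y. M. Lu. Universality laws for high-dimensional learning with random features. *IEEE Trans. Inform. Theory* 69 (2023).

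[19] J. Huang, B. Landon and H.-T. Yau. Transition from Tracy–Widom to Gaussian fluctuations of extremal eigenvalues of sparse Erdős–Rényi graphs. *Ann. Probab.* 48 (2020).

[20] J. Huang, T. McKenzie and H.-T. Yau. Ramanujan property and edge universality of random regular graphs. arXiv:2412.20263.

[21] I. Johnstone. On the distribution of the largest eigenvalue in principal components analysis. *Ann. Statist.* 29 (2001).

[22] D. Kogan, S. Nandy and J. Huang. Extremal eigenvalues of random kernel matrices with polynomial scaling. Preprint, 2024.

[23] B. Landon and H.-T. Yau. Edge statistics of Dyson Brownian motion. arXiv:1712.03881.

[24] J. O. Lee and K. Schnelli. Edge universality for deformed Wigner matrices. *Rev. Math. Phys.* 27 (2015).

[25] J. O. Lee and K. Schnelli. Tracy–Widom distribution for the largest eigenvalue of real sample covariance matrices with general population. *Ann. Appl. Probab.* 26 (2016).

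[26] S. Liu, S. Mohanty, T. Schramm and E. Yang. Local and global expansion in random geometric graphs. *Proc. STOC*, 2023.

[27] C. Louart, Z. Liao and R. Couillet. A random matrix approach to neural networks. *Ann. Appl. Probab.* 28 (2018).

[28] Y. M. Lu and H.-T. Yau. An equivalence principle for the spectrum of random inner-product kernel matrices with polynomial scalings. arXiv:2205.06308.

[29] N. Pillai and J. Yin. Edge universality of correlation matrices. *Ann. Statist.* 40 (2012).

[30] A. Soshnikov. Universality at the edge of the spectrum in Wigner random matrices. *Comm. Math. Phys.* 207 (1999).

[31] C. Tracy and H. Widom. On orthogonal and symplectic matrix ensembles. *Comm. Math. Phys.* 177 (1996).

[32] Z. Zhang and G. Pan. Tracy–Widom law for the extreme eigenvalues of large signal-plus-noise matrices. arXiv:2009.12031.
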